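\documentclass[12pt]{article}

\usepackage{latexsym,amsmath,amssymb}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}}
\newcommand{\cI}{{\cal I}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title{The free volume conjecture for independent sets in regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $i_k(G)$ be the number of independent sets of size $k$ in a graph $G$.
Davies, Jenssen, Perkins and Roberts conjectured that if $G$ is $d$-regular on
$n$ vertices, $2d$ divides $n$, and $H$ is the disjoint union of $n/2d$ copies
of $K_{d,d}$, then
$$
\frac{i_{k+1}(G)}{i_k(G)} \leq \frac{i_{k+1}(H)}{i_k(H)}
$$
whenever $i_k(G)>0$. Equivalently, $H$ maximizes the expected number of vertices
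that can be added to a uniformly random independent set of size $k$. We prove
this conjecture for all $n$, $d$ and $k$.

The inequality is a common strengthening of the Kahn--Zhao theorem, the
occupancy fraction theorem, and Kahn's conjecture on independent sets of a fixed
size. We obtain it as a special case of a sharp result for graphs of maximum
degree at most $d$ with at least $md^2$ edges.
\end{abstract}

\section{Introduction}

All graphs here are finite and simple. Let $\cI_k(G)$ be the family of
independent sets of size $k$ in $G$, let $i_k(G)=|\cI_k(G)|$, and let
$P(\lambda,G)=\sum_k i_k(G)\lambda^k$. Fix $d\geq 1$, and let $H_{m,r}$ be the
disjoint union of $m$ copies of $K_{d,d}$ and $r$ isolated vertices. When $2d$
divides $n$ we abbreviate $H_{n/2d,0}$ to $H$. In how strong a sense is $H$
extremal among the $d$-regular graphs on $n$ vertices?

Alon \cite{Alon} suggested that $H$ has the most independent sets. Kahn
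\cite{Kahn} proved this among bipartite graphs, and Galvin and Tetali \cite{GT}
extended his result to $P(\lambda,G)$ for all $\lambda>0$. For general
$d$-regular $G$, Galvin \cite{Galvin} showed that
$P(\lambda,G)\leq(1+\lambda)^{n/2}2^{(1+o(1))n/2d}$ as $d\to\infty$, and Zhao
\cite{Zhao} obtained the exact bound
\begin{equation}\label{zhao}
P(\lambda,G)\leq P(\lambda,H).
\end{equation}

There are two well-known ways to strengthen (\ref{zhao}). The first is the
occupancy fraction theorem of Davies, Jenssen, Perkins and Roberts \cite{DJPR1},
\begin{equation}\label{occ}
\frac{P'(\lambda,G)}{P(\lambda,G)}\leq\frac{P'(\lambda,H)}{P(\lambda,H)}
\qquad(\lambda>0).
\end{equation}
The second is the conjecture of Kahn \cite{Kahn} that
\begin{equation}\label{coef}
i_k(G)\leq i_k(H)\qquad\mbox{for all }k.
\end{equation}
Approximate forms of (\ref{coef}) appear in \cite{CGT,Galvin,DJPR1}. It was
proved for $k\geq\varepsilon n$ and $n\geq n_0(d,\varepsilon)$ in \cite{DJPR2},
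and for all $k$ and $n\geq n_0(d)$ by Davies, Jenssen and Perkins \cite{DJP}.

Davies, Jenssen, Perkins and Roberts \cite{DJPR1,DJPR2} proposed a single
statement from which all of these follow.

\begin{conj}\label{conj-fv}
If $G$ is $d$-regular on $n$ vertices, $2d$ divides $n$, and $i_k(G)>0$, then
$$
\frac{i_{k+1}(G)}{i_k(G)}\leq\frac{i_{k+1}(H)}{i_k(H)}.
$$
\end{conj}

Call a vertex {\em covered} by $I$ if it has a neighbor in $I$, and let $N(I)$
be the set of covered vertices. In any graph on $n$ vertices, double counting
gives
\begin{equation}\label{double}
(k+1)\,i_{k+1}(G)=\sum_{I\in\cI_k(G)}\bigl(n-k-|N(I)|\bigr).
\end{equation}
The summand is the {\em free volume} of $I$, so the conjecture says that $H$
maximizes the expected free volume at every size. The corresponding minimum is
attained by unions of cliques and can be read off from (\ref{double}); this is
the argument of Cutler and Radcliffe \cite{CR} (see also \cite{DJPR2}). The
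maximum is harder. Upper bounds on individual coefficients, even sharp ones, do
not determine it, because $i_k(G)$ may be far smaller than $i_k(H)$.

We prove Conjecture \ref{conj-fv}. It is the case $r=0$ of the following
theorem.

\begin{thm}\label{thm-main}
Let $d\geq1$ and $m,r\geq0$ be integers. Let $G$ have $2dm+r$ vertices, maximum
degree at most $d$, and at least $md^2$ edges. Then for $0\leq k\leq dm+r$,
$$
i_{k+1}(G)\leq\frac{i_{k+1}(H_{m,r})}{i_k(H_{m,r})}\;i_k(G).
$$
\end{thm}

In the next statement, the hard-core model on $G$ at activity $\lambda$ selects
an independent set $I$ with probability $\lambda^{|I|}/P(\lambda,G)$.

\begin{cor}\label{cor-main}
Let $G$ be $d$-regular on $n$ vertices, where $d\geq2$ and $2d$ divides $n$.
\begin{enumerate}
\item[(a)] The quotient $i_k(G)/i_k(H)$ is non-increasing for $0\leq k\leq n/2$.
In particular, (\ref{coef}) holds.
\item[(b)] At every activity, the size of a hard-core sample from $G$ is
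stochastically dominated by the size of a hard-core sample from $H$.
\item[(c)] $i_{k+1}(G)\leq i_k(G)$ for all
$k\geq\frac n4\left(1+(3/4)^d\right)$.
\end{enumerate}
\end{cor}

Part (b) extends (\ref{occ}) from means to whole distributions. Part (c) bears
on the shape of the independent set sequence of a regular graph, studied in
\cite{Galvin2}. For bipartite $G$, a theorem of Levit and Mandrescu \cite{LM}
gives the same conclusion from about $n/3$ onwards. The constant $1/4$ is best
possible, as $H$ shows.

\medskip

Our starting point is the local argument of \cite{DJPR1}. In the hard-core
model, the probability that a vertex $v$ is covered is at least
$1-(1+\lambda)^{-d}$ times the expected proportion of its neighbors that are
uncovered. When the size of $I$ is fixed there is no $\lambda$. We replace it by
the ratios $i_{k-1}/i_k$ in a sequence of subgraphs, obtained by deleting the
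closed neighborhood of one neighbor of $v$ and then deleting the other neighbors
one at a time. As in the work of Sah, Sawhney, Stoner and Zhao \cite{SSSZ},
admitting irregular graphs is what makes an induction possible.

The difficulty is that these subgraphs may have too few edges for Theorem
\ref{thm-main} to apply. We therefore carry the missing edges through the
induction, at the price of an error term. A deleted vertex that takes edges with
it is sometimes covered, and this produces a gain in the deletion recurrence for
$i_k$. A switching argument shows that the gain always pays for the error.

Section \ref{sec-tools} contains three lemmas. Theorem \ref{thm-main} and
Corollary \ref{cor-main} are proved in Section \ref{sec-proof}.

\section{Tools}\label{sec-tools}

For $0\leq k\leq dm+r$, let $\nu_k(m,r)$ be the average of $|N(I)|$ over
$I\in\cI_k(H_{m,r})$. For larger $k$ put $\nu_k(m,r)=dm$. In $H_{m,r}$, the
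number $|N(I)|$ is $d$ times the number of copies of $K_{d,d}$ that $I$ meets.
Hence
\begin{equation}\label{nu-basic}
\nu_k(m,r)\leq d\min\{k,m\},\qquad
\nu_k(m,r)=dm\ \mbox{ if }k>d(m-1)+r.
\end{equation}
The first lemma measures the effect of one more isolated vertex.

\begin{lemma}\label{lem-gap}
For $k\geq1$ we have $0\leq\nu_k(m,r)-\nu_k(m,r+1)\leq k$.
\end{lemma}

\noindent{\em Proof}: If $m=0$ or $k>dm+r$, both terms equal $dm$. Otherwise put
$h_j=i_j(H_{m,r})$, so that $h_k>0$ and $i_j(H_{m,r+1})=h_j+h_{j-1}$. By
(\ref{double}),
$$
1+\nu_k(m,r)-\nu_k(m,r+1)
=(k+1)\left(\frac{h_{k+1}+h_k}{h_k+h_{k-1}}-\frac{h_{k+1}}{h_k}\right)\leq k+1.
$$

For the lower bound, note that $\nu_k(m,r+1)$ is a weighted average of
$\nu_k(m,r)$ and $\nu_{k-1}(m,r)$. So it suffices to show that $\nu_j(m,r)$ is
non-decreasing for $j\leq dm+r$. With $M_j=i_j(H_{m-1,r})$ we have
$\nu_j(m,r)=dm(1-M_j/h_j)$. The polynomials $1+\lambda$ and
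$P(\lambda,K_{d,d})=2(1+\lambda)^d-1$ have positive log-concave coefficients,
and this property is preserved by products (see \cite{Stanley}). Thus $(M_j)$ is
log-concave, and
$$
\frac{h_j}{M_j}=\sum_l i_l(K_{d,d})\frac{M_{j-l}}{M_j}
$$
is non-decreasing as long as $M_j>0$. After that, $M_j/h_j=0$. \qed

\medskip

Fix $k\geq1$. Call a real sequence $\rho_0,\ldots,\rho_{d-1}$ {\em admissible}
if $1\leq\rho_j-\rho_{j+1}\leq k$ for $0\leq j\leq d-2$. If $\rho_{d-1}\leq0$,
put $\gamma=1$. If $\rho_{d-1}>0$, put
$$
\mu_j=\prod_{i=j}^{d-1}\frac{\rho_i}{\rho_i+k}\quad(0\leq j\leq d),
\qquad \gamma=1-\mu_0,
$$
so that $\mu_{j+1}=\mu_j(1+k/\rho_j)$ and $\mu_d=1$. In both cases let
$$
g=\frac{\gamma}{1+\gamma}\leq\frac12.
$$
The number $\gamma$ will take the place of $1-(1+\lambda)^{-d}$. The next lemma
supplies the weights with which we combine the inequalities coming from the
induction.

\begin{lemma}\label{lem-weights}
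Let $(\rho_j)$ be admissible, let $1\leq s\leq d$, and let $x\geq0$. There are
numbers $0\leq\pi_0\leq\cdots\leq\pi_{s-1}$ with sum $\gamma$ such that, for all
$b_0,\ldots,b_{s-1}\geq0$,
$$
\sum_{j=0}^{s-1}\pi_j\left(b_0+\cdots+b_j+\frac{\rho_j+x}{k}\,b_j\right)
\leq\sum_{j=0}^{s-1}b_j+(d-s+\gamma x)\,b_{s-1}.
$$
\end{lemma}

\noindent{\em Proof}: If $\rho_{d-1}\leq0$ then $\rho_{s-1}\leq k(d-s)$, and we
may take $\pi_{s-1}=1$ and all other weights zero.

Suppose that $\rho_{d-1}>0$. Define $q_0=\mu_0$ and
$q_{j+1}=q_j(1+k/(\rho_j+x))$, so that $q_j\leq\mu_j\leq1$. Take
$\pi_j=q_{j+1}-q_j$ for $j<s-1$, and $\pi_{s-1}=1-q_{s-1}$. These weights sum to
$\gamma$. They are non-decreasing, because $q_{j+1}-q_j=kq_j/(\rho_j+x)$
increases with $j$ and $q_s\leq1$. On the left of the desired inequality, the
coefficient of $b_j$ for $j<s-1$ is $(1-q_j)+q_j=1$. The coefficient of
$b_{s-1}$ is
$$
(1-q_{s-1})\left(1+\frac{\rho_{s-1}+x}{k}\right)
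=1+\frac{(1-q_s)(\rho_{s-1}+x)}{k}.
$$

We claim that for $1\leq j\leq d$,
\begin{equation}\label{two}
(1-\mu_j)\rho_{j-1}\leq k(d-j),\qquad
(\mu_j-q_j)(\rho_{j-1}+x)\leq kx(\mu_j-\mu_0).
\end{equation}
The first inequality follows by downward induction from $j=d$, since
$$
(1-\mu_j)\rho_{j-1}\leq(1-\mu_j)(\rho_j+k)=(1-\mu_{j+1})\rho_j+k.
$$
For the second we use upward induction and the identity
$$
(\mu_{j+1}-q_{j+1})(\rho_j+x)=\frac{kx\mu_j}{\rho_j}+(\mu_j-q_j)(\rho_j+x+k).
$$
At $j=0$ the right side is $x(\mu_1-\mu_0)$. For $j\geq1$, admissibility gives
$(\rho_j+x+k)/(\rho_{j-1}+x)\leq1+(k-1)/\rho_j$, so the right side is at most
$$
kx\left(\frac{\mu_j}{\rho_j}+(\mu_j-\mu_0)\left(1+\frac{k-1}{\rho_j}\right)\right)
\leq kx(\mu_{j+1}-\mu_0).
$$
This proves (\ref{two}). Taking $j=s$, we get
$$
(1-q_s)(\rho_{s-1}+x)\leq k(d-s)+x(1-\mu_s)+kx(\mu_s-\mu_0)\leq k(d-s+\gamma x),
$$
which is the required bound on the last coefficient. \qed

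\medskip

The last lemma concerns the particular sequence that we use.

\begin{lemma}\label{lem-rho}
Let $m\geq1$, $r\geq0$, $k\geq2$ and $n\geq2dm+r$. The sequence
\begin{equation}\label{rho}
\rho_j=n-d-j-k-\nu_{k-1}(m-1,\,r+d-1-j)\qquad(0\leq j\leq d-1)
\end{equation}
is admissible, and the following hold, where $R=\max\{\rho_{d-1},0\}/d$.
\begin{enumerate}
\item[(a)] $2g(n-dm-r)\geq\nu_k(m,r)$, with equality if $n=2dm+r$.
\item[(b)] $g\left(R+\frac{3k+1}{2}\right)\leq k$.
\item[(c)] If $k=3$ then $g(R+7)\leq15/4$.
\end{enumerate}
\end{lemma}

\noindent{\em Proof}: Admissibility is Lemma \ref{lem-gap} with $k-1$ in place
of $k$.

For (a), suppose first that $n=2dm+r$. If $k>d(m-1)+r$, then (\ref{nu-basic})
gives $\rho_{d-1}=d(m-1)+r+1-k\leq0$, and both sides equal $dm$. Otherwise the
numbers $f_l=i_k(H_{m-1,r+l})$, $l\geq0$, are positive. By (\ref{double}),
$$
\rho_j=\frac{kf_{d-1-j}}{i_{k-1}(H_{m-1,r+d-1-j})},\qquad\mbox{so}\qquad
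\frac{\rho_j}{\rho_j+k}=\frac{f_{d-1-j}}{f_{d-j}}.
$$
Hence $\gamma=1-f_0/f_d$. Since $i_k(H_{m,r})=2f_d-f_0$, we obtain
$$
\nu_k(m,r)=dm\left(1-\frac{f_0}{2f_d-f_0}\right)=2g\,dm.
$$

Now let $n$ increase as a real variable. Then $\gamma$ is continuous and
non-increasing, so it is enough to show that $(n-dm-r)\gamma$ is non-decreasing.
This is clear while $\rho_{d-1}\leq0$. When $\rho_{d-1}>0$ we have
$\mu_{j+1}(\rho_{j+1}+k)\geq\mu_{j+1}\rho_j=\mu_j(\rho_j+k)$, and therefore
$$
\gamma=\sum_{j=0}^{d-1}\frac{k\mu_j}{\rho_j}
\geq(\rho_0+k)\,\mu_0\sum_{j=0}^{d-1}\frac{k}{\rho_j(\rho_j+k)}
=-(\rho_0+k)\frac{\partial\gamma}{\partial n}.
$$
As $\rho_0+k\geq n-dm$ by (\ref{nu-basic}), this proves (a).

If $R>0$, then $\rho_{d-1-i}\geq dR+i$ and Bernoulli's inequality give
$$
1-\gamma\geq\prod_{i=0}^{d-1}\left(\frac{dR+i}{dR+i+1}\right)^k
=\left(\frac{R}{R+1}\right)^k.
$$
The resulting bound on $\gamma$ is trivial if $R=0$. Next,
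$$
(2R+k+1)\left((R+1)^k-R^k\right)\leq2k(R+1)^k.
$$
Indeed, the coefficients of $R^k$ agree, and for those of $R^{k-i}$ with
$i\geq1$ we use $2\binom{k}{i+1}\leq(k-1)\binom ki$. Thus
$1/g=1+1/\gamma\geq(2R+3k+1)/2k$, which is (b).

For $k=3$ the same bound on $\gamma$ gives
$g\leq(3R^2+3R+1)/(R^3+6R^2+6R+2)$. So (c) follows from
$3R^3-6R^2+2R+2\geq0$. This is clear for $R\geq2$. For $R\leq2$, write the left
side as $3R(R-1)^2+2-R$. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

\subsection{The inductive statement}

Let $G$ have maximum degree at most $d$. We write $e(G)$ for its number of
edges, $d_v$ for the degree of $v$, and $s_v(I)$ for the number of neighbors of
$v$ in $I$.

Missing edges are recorded as follows. A {\em credit} on $G$ consists of a
number $Y\geq0$ and numbers $\delta_z$ with $0\leq\delta_z\leq1-d_z/d$ for
$z\in V(G)$. Given a credit, put
$$
L(I)=Y+\sum_{z:\,s_z(I)\leq1}\delta_z.
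$$

We also need a condition saying that an error term is small enough. Suppose that
$G$ is an induced subgraph of $G^+$, and that $Z\subseteq V(G^+)$ consists of at
most $d$ vertices, each with at most $d-1$ neighbors in $V(G)$. (In the
application $Z$ is the neighborhood of a deleted vertex.) For $I\in\cI_k(G)$ put
$$
B_Z(I)=\frac{|\{z\in Z:s_z(I)\leq1\}|}{d}
+\left(1-\frac{|Z|}{d}\right)\one_{\{|I\cap Z|\geq2\}},
$$
and note that $B_Z(I)\leq1$. A function $C:\cI_k(G)\to[0,\infty)$ is
{\em affordable} if, for all such $G^+$ and $Z$,
\begin{equation}\label{afford}
\sum_{I\in\cI_k(G)}C(I)B_Z(I)
\leq(k+1)\left|\{I\in\cI_k(G^+):I\cap Z\neq\emptyset\}\right|.
\end{equation}
Finally, set
$$
c_1=0,\qquad c_2=\frac{7d-1}{6d-2},\qquad c_3=\frac74,\qquad
c_k=2\quad(k\geq4).
$$
Then $1\leq c_2\leq3/2$, and $1+c_{k-1}/2\leq c_k$ for $k\geq2$.

\begin{prop}\label{prop}
Let $m,r\geq0$ and $k\geq1$, with $k\geq2$ if $m\geq1$. Let $G$ have
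$n\geq2dm+r$ vertices and maximum degree at most $d$. There is an affordable
function $C:\cI_k(G)\to[0,c_k]$ such that every credit with
\begin{equation}\label{enough}
\frac{e(G)}{d}+Y+\sum_z\delta_z\geq n-dm-r
\end{equation}
satisfies
\begin{equation}\label{main}
\sum_{I\in\cI_k(G)}\bigl(|N(I)|+C(I)L(I)\bigr)\geq\nu_k(m,r)\,i_k(G).
\end{equation}
\end{prop}

We use induction on $m$. For $m=0$ take $C=0$. The case $k=2$, $m\geq2$ is a
direct calculation, given next. All other cases are treated in Sections
\ref{sec-step} and \ref{sec-afford}.

\subsection{The case $k=2$, $m\geq2$}

Here $n\geq4d$. Write $e=e(G)$, $i_2=i_2(G)=\binom n2-e$, $w=dm+r$ and
$\nu=\nu_2(m,r)\leq2d$. We take the constant function
$$
C=\frac{d(2n-d-1)}{i_2}.
$$
Since $i_2\geq n(n-1-d)/2$, we have $C\leq2d/n+2d/(n-1-d)\leq c_2$.

If $G$ has $\tau$ triangles, then
$i_3(G)=\binom n3-e(n-2)+\sum_v\binom{d_v}{2}-\tau$. Together with
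(\ref{double}) this gives
\begin{equation}\label{level2}
\sum_{I\in\cI_2(G)}|N(I)|-\nu i_2
=e(2n-3d-1+\nu)-\nu\binom n2+\frac32\sum_v d_v(d-d_v)+3\tau.
\end{equation}
Let $\varphi(n)=d(n-w)(2n-3d-1+\nu)-\nu\binom n2$. Applying (\ref{level2}) to
$H_{m,r}$ shows that $\varphi(2dm+r)=0$. For $n\geq2dm+r$,
$$
\varphi'(n)=(2d-\nu)(n-d-1/2)+2d(n-w)-d^2>0,
$$
so $\varphi(n)\geq0$.

Put $\Lambda=Y+\sum_z\delta_z$. Condition (\ref{enough}) says that
$e\geq d(n-w-\Lambda)$. So the right side of (\ref{level2}) is at least
$$
-C\Lambda i_2+\frac32\sum_v d_v(d-d_v)
\geq-C\left(\Lambda i_2-\sum_v\delta_v\binom{d_v}{2}\right)
\geq-C\sum_{I\in\cI_2(G)}L(I).
$$
This proves (\ref{main}).

The left side of (\ref{afford}) is at most
$$
\frac{|Z|}{d}\,Ci_2+C\left(1-\frac{|Z|}{d}\right)\binom{|Z|}{2}
\leq|Z|\left(2n-d-1+\frac34(d-|Z|)\right).
$$
Each $z\in Z$ has at least $n-d$ non-neighbors in $V(G)\setminus\{z\}$, so the
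right side is at least $3|Z|(n-d)-3\binom{|Z|}{2}$. As $n\geq4d$ and
$|Z|\leq d$, inequality (\ref{afford}) follows.

\subsection{The inductive step}\label{sec-step}

Now let $m\geq1$, and suppose that either $k\geq3$, or $k=2$ and $m=1$. In both
situations the proposition is available for $m-1$ and $k-1$. Take $\rho_j$,
$\gamma$, $g$ and $R$ from Lemma \ref{lem-rho}, write $c=c_{k-1}$, and define
\begin{equation}\label{Cdef}
C(I)=g\left(2+\frac{c\,|N(I)|}{kd}\right).
\end{equation}
Then $C(I)\leq1+c/2\leq c_k$. Fix a credit satisfying (\ref{enough}). In this
subsection we prove (\ref{main}).

\medskip

\noindent{\em Deleting the neighbors of a vertex.} Fix an ordered pair $(u,v)$
of adjacent vertices, and let $G_0=G-u-N(u)$. This graph has at least $d-1$
vertices, of which at most $d_v-1$ are neighbors of $v$. Choose a set
$T\subseteq V(G_0)$ of exactly $d_v-1$ vertices containing all these neighbors,
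and list it in any order as $t_1,\ldots,t_{d_v-1}$. For $0\leq j\leq d_v-1$ put
$$
G_j=G_0-\{t_1,\ldots,t_j\},\qquad a_j=i_k(G_j),\qquad b_j=i_{k-1}(G_j).
$$
For $i\geq1$ let $Z_i=N(t_i)\cap V(G_i)$, and let $\sigma_i$ be the number of
members of $\cI_{k-1}(G_i)$ that meet $Z_i$. Splitting independent sets
according to whether they contain $t_i$ gives $a_{i-1}=a_i+b_i-\sigma_i$. The
number $A_u$ of sets in $\cI_k(G)$ that leave $u$ uncovered is $a_0+b_0$. Hence,
for each $j$,
\begin{equation}\label{peel}
A_u=b_0+\cdots+b_j+a_j-(\sigma_1+\cdots+\sigma_j).
\end{equation}

\medskip

\noindent{\em Applying the induction hypothesis.} Fix $j$. We apply the
proposition to $G_j$ with the parameters $m-1$, $r+d-1-j$ and $k-1$. The graph
$G_j$ has $n-1-d_u-j$ vertices, which is at least the required number. Let
$C'\leq c$ be the resulting affordable function.

For $z\in V(G)\setminus N(u)$ define
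$$
\delta'_z=\delta_z+\frac{|\{1\leq i\leq j:z\in Z_i\}|}{d},
\qquad\mbox{and let}\qquad
Y'=Y+\delta_u+\sum_{i=1}^j\delta'_{t_i}.
$$
Each increment $1/d$ at $z$ corresponds to a deleted edge at $z$. So $Y'$ and
the restriction of $\delta'$ to $V(G_j)$ form a credit on $G_j$. For the same
reason, $\delta'_{t_i}\leq1-|Z_i|/d$ for $i\leq j$. At most
$\sum_{z\in N(u)}d(1-\delta_z)$ edges of $G$ meet $N(u)$, and
$e(G_j)=e(G_0)-\sum_{i\leq j}|Z_i|$. Therefore
$$
\frac{e(G_j)}{d}+Y'+\sum_{z\in V(G_j)}\delta'_z
=\frac{e(G_0)}{d}+Y+\sum_{z\notin N(u)}\delta_z\geq n-dm-r-d_u.
$$
This is exactly condition (\ref{enough}) for $G_j$.

Let $L'$ be the function associated with the new credit, and let
$J\in\cI_{k-1}(G_j)$. We have $s_u(J)=0$, $s_{t_i}(J)=|J\cap Z_i|$ for
$i\leq j$, and $s_z(J)=s_z(J\cup\{u\})$ for $z\notin N(u)$. It follows that
\begin{align*}
L'(J)&=Y+\sum_{z\notin N(u):\,s_z(J)\leq1}\delta'_z
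+\sum_{i\leq j:\,|J\cap Z_i|\geq2}\delta'_{t_i}\\
&\leq L(J\cup\{u\})+\sum_{i=1}^jB_{Z_i}(J).
\end{align*}
Every vertex of $Z_i$ is adjacent to $t_i$, so it has at most $d-1$ neighbors in
$G_j$. We may thus use the affordability of $C'$ with $G^+=G_i$ and $Z=Z_i$, to
get $\sum_JC'(J)B_{Z_i}(J)\leq k\sigma_i$. Now (\ref{double}) and (\ref{main})
for $G_j$, together with (\ref{rho}), give
$$
ka_j\leq(\rho_j+d-d_u)\,b_j+c\sum_{J\in\cI_{k-1}(G_j)}L(J\cup\{u\})
+k(\sigma_1+\cdots+\sigma_j).
$$
When we substitute this in (\ref{peel}) the terms $\sigma_i$ cancel, leaving
\begin{equation}\label{each-j}
A_u\leq b_0+\cdots+b_j+\frac{\rho_j+d-d_u}{k}\,b_j
+\frac ck\sum_{J\in\cI_{k-1}(G_j)}L(J\cup\{u\}).
\end{equation}

\medskip

\noindent{\em Averaging.} Multiply (\ref{each-j}) by the weight $\pi_j$ of Lemma
\ref{lem-weights}, with $s=d_v$ and $x=d-d_u$, and sum over $j$. Then average
over all orderings of $T$; the weights do not depend on the ordering.

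To evaluate the result, take $J\in\cI_{k-1}(G_0)$ and put $I=J\cup\{u\}$. Let
$p_j$ be the probability that $J$ misses $\{t_1,\ldots,t_j\}$. Then
$$
\sum_{j=0}^{d_v-1}p_j=\frac{d_v}{1+|J\cap T|}\leq\frac{d_v}{s_v(I)},
\qquad p_{d_v-1}\leq\one_{\{s_v(I)=1\}}.
$$
Since $p_j$ is non-increasing and $\pi_j$ is non-decreasing, Chebyshev's sum
inequality also gives $\sum_j\pi_jp_j\leq\gamma/s_v(I)$. We conclude that
\begin{equation}\label{local}
\gamma A_u\leq\sum_{I\in\cI_k(G):\,u\in I}
\left(\frac{d_v+\gamma cL(I)/k}{s_v(I)}
+\bigl(d-d_v+\gamma(d-d_u)\bigr)\one_{\{s_v(I)=1\}}\right).
\end{equation}

\medskip

\noindent{\em Summing over edges.} We sum (\ref{local}) over all ordered pairs
$(u,v)$ of adjacent vertices. Below, $I$ ranges over $\cI_k(G)$. The left sides
add up to
$$
\gamma\sum_I\Bigl(2e(G)-\sum_{v\in N(I)}d_v\Bigr).
$$
Replacing $u$ by $v$ is a bijection from $\{I:u\in I,\ s_v(I)=1\}$ to
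$\{I:v\in I,\ s_u(I)=1\}$. Using this for the terms $\gamma(d-d_u)$, we find
that the right sides add up to
$$
\sum_I\Bigl(\sum_{v\in N(I)}d_v+\frac{\gamma c}{k}|N(I)|L(I)
+(1+\gamma)\sum_{v:\,s_v(I)=1}(d-d_v)\Bigr).
$$
Rearranging and dividing by $d(1+\gamma)$, we obtain
$$
\sum_I\Bigl(\frac{2g\,e(G)}{d}+\sum_{v:\,s_v(I)\geq2}\Bigl(1-\frac{d_v}{d}\Bigr)\Bigr)
\leq\sum_I\Bigl(|N(I)|+\frac{gc}{kd}|N(I)|L(I)\Bigr).
$$
We have $1-d_v/d\geq\delta_v\geq2g\delta_v$. By (\ref{enough}), each summand on
the left is therefore at least $2g(n-dm-r-L(I))$. Inequality (\ref{main}) now
follows from (\ref{Cdef}) and Lemma \ref{lem-rho}(a).

\subsection{The function $C$ is affordable}\label{sec-afford}

It remains to verify (\ref{afford}) for the function (\ref{Cdef}). We distribute
the left side of (\ref{afford}) among the members of $\cI_k(G^+)$ that meet $Z$,
and show that each receives at most $k+1$. The contribution of $I\in\cI_k(G)$ is
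distributed as follows.
\begin{itemize}
\item If $I$ meets $Z$, it keeps its contribution, which is at most $C(I)$.
\item If $I$ misses $Z$, then for each $z\in Z$ with exactly one neighbor $a$ in
$I$, it sends $C(I)/d$ to $(I\setminus\{a\})\cup\{z\}$.
\item If $I$ misses $Z$, then for each $z\in Z$ with no neighbor in $I$ and each
$a\in I$, it sends $C(I)/(kd)$ to $(I\setminus\{a\})\cup\{z\}$.
\end{itemize}

A set with two or more vertices in $Z$ receives at most $c_k\leq2$. Any other
recipient has the form $J\cup\{z\}$, where $z\in Z$ and $J\in\cI_{k-1}(G)$
misses $Z$. Taking neighborhoods in $G$, write $|N(J)|=(k-1-y)d$, where
$y\geq0$. Every set $I$ that contributes to $J\cup\{z\}$ contains $J$, and so
has $C(I)\leq g(2+c-cy/k)$. Apart from $J\cup\{z\}$ itself, these sets have the
form $J\cup\{a\}$. There are at most $n-k+1-|N(J)|$ choices of $a$, and at most
$d-1$ of them are adjacent to $z$. The amount $W$ received by $J\cup\{z\}$
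therefore satisfies
\begin{equation}\label{charge}
W\leq g\left(2+c-\frac{cy}{k}\right)
\left(1+\frac{n-k+1-|N(J)|}{kd}+\frac{(d-1)(k-1)}{kd}\right).
\end{equation}
By (\ref{rho}), $n-k+1\leq(R+2)d+\nu_{k-1}(m-1,r)$. Also, Lemma
\ref{lem-rho}(b) and $g\leq1/2$ give
\begin{equation}\label{gbound}
g(R+2k+1)\leq\frac{5k+1}{4}.
\end{equation}

If $k=2$ and $m=1$, then $c=0$ and $\nu_{k-1}(m-1,r)=0$. So
$W\leq g(R+5)\leq11/4<3$.

For $k\geq3$ we use $\nu_{k-1}(m-1,r)\leq(k-1)d$ and $g\leq1/2$ in
(\ref{charge}), which gives
\begin{equation}\label{charge2}
kW\leq\left(2+c-\frac{cy}{k}\right)
\left(g\Bigl(R+2k+1-\frac{k-1}{d}\Bigr)+\frac y2\right).
\end{equation}

Suppose that $k\geq4$. By (\ref{gbound}),
$$
kW\leq\left(2+c-\frac{cy}{k}\right)\left(\frac{5k+1}{4}+\frac y2\right).
$$
The right side is a concave quadratic in $y$ whose linear coefficient is less
than $1-3c/4<0$. Hence $W\leq(2+c)(5k+1)/4k$. For $k=4$ this is $315/64<5$, and
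for $k\geq5$ it is $5+1/k<k+1$.

Finally, suppose that $k=3$, so that $c=(7d-1)/(6d-2)$. Parts (b) and (c) of
Lemma \ref{lem-rho} give
$$
g\left(R+7-\frac2d\right)=\left(1-\frac1d\right)g(R+7)+\frac1d\,g(R+5)
\leq\frac{15}{4}-\frac{3}{4d}.
$$
Inserting this in (\ref{charge2}) and expanding,
$$
3W\leq\frac{3(19d-5)(5d-1)}{8d(3d-1)}+\frac{d+1}{8d}\,y-\frac c6\,y^2
\leq\frac{95}{8}+\frac y4-\frac{y^2}{6}\leq\frac{95}{8}+\frac{3}{32}<12.
$$
Thus $W\leq k+1$ in every case, and Proposition \ref{prop} is proved. \qed

\subsection{Completing the proofs}

\noindent{\em Proof of Theorem \ref{thm-main}}: Put $n=2dm+r$. The cases $k=0,1$
follow from $i_1(G)=n$ and $i_2(G)=\binom n2-e(G)$. For $k\geq2$, the zero
credit satisfies (\ref{enough}), because $e(G)\geq md^2$. Proposition \ref{prop}
and (\ref{double}) give
\begin{equation}\label{final}
(k+1)\,i_{k+1}(G)\leq\bigl(n-k-\nu_k(m,r)\bigr)\,i_k(G).
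\end{equation}
By (\ref{double}) for $H_{m,r}$, the factor on the right equals
$(k+1)i_{k+1}(H_{m,r})/i_k(H_{m,r})$. \qed

\medskip

\noindent{\em Proof of Corollary \ref{cor-main}}: Both $i_k(G)$ and $i_k(H)$
vanish for $k>n/2$. Part (a) is Theorem \ref{thm-main} with $r=0$, together with
$i_0(G)=i_0(H)=1$. By (a), the two distributions in (b) have a non-increasing
likelihood ratio, and this implies stochastic domination.

For (c), note that $k\geq2$, and use Lemma \ref{lem-rho} with $m=n/2d$ and
$r=0$. We may assume that $k\leq n/2$. Since $\rho_j+k\leq n$, we have
$1-\gamma\leq(1-k/n)^d\leq(3/4)^d$. Also $\nu_k(m,0)=gn\geq\gamma n/2$. So the
factor on the right of (\ref{final}) is at most
$\frac n2\left(1+(3/4)^d\right)-k\leq k$. \qed

\end{document}
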